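\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}

\begin{document}

\title[Divisors computing mld on smooth threefolds]{The optimal order of discrepancies of divisors computing minimal log discrepancies on smooth threefolds}
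\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth threefold of arbitrary characteristic and $\fa$ an $\mathbb R$-ideal with exponents in $\frac1r\Z$. We show that the minimal log discrepancy of $(X,\fa)$ at a closed point is computed by a divisor $E$ with $k_E+1=O(r^6)$, where the implied constant is absolute and effective. An example shows that the exponent $6$ is optimal.
\end{abstract}
\maketitle

\section{Introduction}
Let $X$ be a smooth variety over an algebraically closed field $k$, let $0\in X$ be a closed point with maximal ideal $\fm$, and let $\fa=\prod_j\fa_j^{\lambda_j}$ be an $\mathbb R$-ideal. A prime divisor $E$ over $X$ has discrepancy $k_E$, and we put $a(E;X,\fa)=k_E+1-\sum_j\lambda_j\val_E(\fa_j)$. The infimum of these numbers over all $E$ with center $0$ is the minimal log discrepancy $\mld(0;X,\fa)$. Such an $E$ \emph{computes} it if $a(E;X,\fa)$ is negative or equal to the infimum. Musta\c t\u a and Nakamura \cite{MN} predicted the following.

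\begin{conj}\label{conj}
If the exponents of $\fa$ lie in a finite set $I$, then $\mld(0;X,\fa)$ is computed by a divisor $E$ with $k_E$ bounded in terms of $\dim X$ and $I$.
\end{conj}

For surfaces this is proved in \cite{MN} in characteristic $0$ and by Ishii \cite{Is1} in general. Han and Luo \cite{HL} found an explicit bound. Chen \cite{Ch} found one of optimal order, in terms of $\inf I$ and the infimum $\gamma$ of the positive numbers $\sum n_ib_i-1$ with $n_i\in\Z_{\ge0}$, $b_i\in I$. For rational exponents his result gives the following.

\begin{thm}[{\cite[Theorem 1.3]{Ch}}]\label{chen}
If $\dim X=2$ and the exponents of $\fa$ lie in $\frac1r\Z$, then $\mld(0;X,\fa)$ is computed by a divisor $E$ with $k_E+1\le(r+1)^2+1$.
\end{thm}

In dimension three, Kawakita \cite{Ka2} proved Conjecture \ref{conj} in characteristic $0$. His proof uses generic limits and gives no value for the bound. Ishii \cite{Is2} treated, in any characteristic, ``general'' pairs whose mld is at least $1$. We know of no effective bound for threefolds in the literature. Our main theorem extends Theorem \ref{chen} to dimension three, again in every characteristic and with the optimal order of growth.

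\begin{thm}\label{main}
There is an absolute, effectively computable constant $C$ with the following property. Let $X$ be a smooth threefold over an algebraically closed field of any characteristic, $r$ a positive integer, and $\fa$ an $\mathbb R$-ideal with exponents in $\frac1r\Z$. Then $\mld(0;X,\fa)$ is computed by a prime divisor $E$ such that
\begin{itemize}
\item[(1)] $\val_E(\fm)\le Cr^3$;
\item[(2)] $k_E+1\le131\,r^3\val_E(\fm)$.
\end{itemize}
In particular, $k_E+1\le131\,Cr^6$.
\end{thm}

\begin{rem}\label{cons}
The theorem covers both $\mld\ge0$ and $\mld=-\infty$. It has two immediate consequences. First, the mld of $\fc^{1/r}$, for an ideal $\fc$, depends only on $\fc+\fm^N$ as soon as $N>131r^4$. Second, if $\fa$ is not log canonical at $0$, then its log canonical threshold is at most $1-(131Cr^7+1)^{-1}$.
\end{rem}

We do not determine the best constants, and we do not treat irrational exponents. The first example below shows that all the powers of $r$ above are optimal. The second shows that in dimension three no bound in terms of $\inf I$ and $\gamma$ exists. Both are verified in Section 5.

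\begin{exa}\label{e1}
Take the Sylvester-type numbers $a=r+1$, $b=ra+1$, $c=rab+1$, and let $\fa=(x_1^c,x_2^b,x_3^a)^{1/r}$ on $\mathbb A^3$. Every divisor $E$ computing the mld satisfies $\val_E(\fm)>r^3$ and $k_E+1>r^3\val_E(\fm)>r^6$. The log canonical threshold is $1-1/(abc)$, and adding $\fm^{c-1}$ to the ideal changes the mld.
\end{exa}

\begin{exa}\label{e2}
For $n\ge6$ let $I=\{\lambda\}$ with $\lambda=\frac56+\frac1n$, so that $\inf I>\frac56$ and $\gamma>\frac23$. Every divisor computing the mld of $(x_1^n,x_2^3,x_3^2)^\lambda$ has $k_E+1\ge n\lambda$.
\end{exa}

Chen's proof reduces to monomial ideals. This is impossible for threefolds, where one weighted blow-up need not compute the mld (see \cite{Is2}). Following \cite{Ka1,Is2}, we begin with a weighted blow-up adapted to a given divisor and a B\'ezout estimate. After it, the ideal is locally generated by polynomials of degree $2r$ in one variable over a surface. We regard them as binary forms and, over each valuation of the surface, pass to a semistable model, in the spirit of Koll\'ar \cite{Ko}. This produces a concave piecewise linear function, which takes the place of the Newton polygon. We then bound its slopes.

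\medskip
\noindent\textbf{Notation.}
\begin{enumerate}
\item A \emph{valuation} is a multiple $v=\lambda\val_E$ with $\lambda\in\Q_{>0}$, and $A(v)=\lambda(k_E+1)$. The \emph{denominator} of $v$ is that of $\lambda$. We call $v$ \emph{integral} if $\lambda\in\Z$ and \emph{primitive} if $\lambda=1$.
\item The value, or the order, of a set of functions is the minimum over its members.
\item A vector $w\in\Q_{\ge0}^n$ also denotes the monomial valuation with these weights, and $|w|=\sum w_i$. The \emph{initial forms} of an ideal $\fc$ are those of the $f\in\fc$ with $w(f)=w(\fc)$.
\item Constants in $O(\cdot)$ are effective, and absolute unless stated otherwise.
\end{enumerate}

\section{Preliminaries}
We use two standard facts.

\smallskip
\noindent(F1) Nonzero ideals of an excellent regular local ring $R$ of dimension three have log resolutions \cite[Proposition 4.4]{CP}, \cite{CJS}. A log resolution pulls back to one over $\widehat R$ with the same multiplicities and the same nonempty strata. Replacing a valuation by the monomial valuation with the same values on the components does not increase $A$. Hence an integral valuation can be carried from $R$ to $\widehat R$, or back, keeping its values on finitely many given ideals (not all values zero) and not increasing $A$.

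\smallskip
\noindent(F2) (Inversion of adjunction on surfaces.) Let $t$ be a regular parameter of a two-dimensional regular local ring. If $f$ has order at most $r$ on $t=0$, then $A(v)\ge v(t)+v(f)/r$ for all $v$.

\smallskip
Write $\fa=\fc^{1/r}$ with $\fc$ an ideal. By (F1) some divisor computes the mld. Adding a high power of $\fm$ to $\fc$ keeps the log discrepancy of that divisor and lowers no other. So we may assume that $\fc$ is $\fm$-primary. For any choice of coordinates we may then take $X=\mathbb A^3$, with $\fc$ generated by polynomials. Put
\[a(v)=A(v)-v(\fc)/r.\]

\begin{defn}
A valuation $u$ \emph{improves} $v$ if $a(u)<0$ or $a(u)\le a(v)$.
\end{defn}

\begin{lem}\label{mult}
Let $0<w_1\le w_2\le w_3\le w_1+w_2$, and let $\fp\subset k[x_1,x_2,x_3]$ be a $w$-homogeneous prime satisfying one of the following.
\begin{itemize}
\item[(B)] $w_3=w_1+w_2$, $x_3\in\fp$, and no homogeneous element of $\fp\cap k[x_1,x_2]$ has a linear term.
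\item[(C)] No homogeneous element of $\fp$ has a linear term.
\end{itemize}
Then $\ord_\fp f\le2\deg f/|w|$ for every homogeneous $f\ne0$.
\end{lem}
\begin{proof}
An irreducible homogeneous $\phi$ without linear term has a monomial not involving $x_1$, so $\deg\phi\ge2w_2\ge|w|/2$. In case (B), $\deg x_3=|w|/2$. This settles principal $\fp$. If $\fp=(x_3,\phi)$ in case (B), write $f=x_3^if'$ with $x_3\nmid f'$. Then $\ord_\fp f\le i+\ord_\phi f'(x_1,x_2,0)$, which suffices.

It remains to treat case (C) with $\fp$ of height two. Scale $w$ to a primitive integer vector, and scale the $x_i$ so that $\fp$ defines the orbit of $(1,1,1)$. We claim that $\fp$ contains an irreducible binomial $\phi$ with $\deg\phi\le2w_1w_2w_3/|w|$. If $g=\gcd(w_1,w_2)\ge2$, take $x_2^{w_1/g}-x_1^{w_2/g}$. Suppose $g=1$. By (C), $w_3$ is not in the semigroup generated by $w_1,w_2$. So $w_3=w_1w_2-iw_1-jw_2$ with $i,j\ge1$, and $|w|\le w_1w_2$. The degrees of $x_1^ix_3-x_2^{w_1-j}$ and $x_2^jx_3-x_1^{w_2-i}$ add up to $w_3+w_1w_2$. As $|w|\le3w_3$, we have $(w_3+w_1w_2)|w|\le4w_1w_2w_3$, so one of the two will do.

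Write $f=\phi^if'$ with $\phi\nmid f'$. We have $\ord_\fp\phi=1\le2\deg\phi/|w|$. The weighted B\'ezout theorem gives $\ord_\fp f'\le\deg\phi\deg f'/(w_1w_2w_3)\le2\deg f'/|w|$.
\end{proof}

Put $\Pi_n=\{(1,w_2,w_3)\mid n+1\le w_2\le n+2,\ w_2\le w_3\le w_2+1\}$. For a monomial valuation $w\le v$, let $\fp$ be the prime generated by the $w$-homogeneous $f$ with $v(f)>w(f)$.

\begin{lem}\label{adapt}
Let $v(\fm)=1$. There are coordinates, an integer $0\le n\le3r$ with $a(1,n,n)\le3$, and $w\in\Pi_n$ with $w\le v$, such that one of the following holds.
\begin{itemize}
\item[(A)] $w=(1,j,j)$ with $j\in\Z$, $v(x_1)=1$, and $\fp=(x_2,x_3)$.
\item[(B)] $w_i=v(x_i)$ for $i=1,2$, and $\fp$ satisfies {\rm(B)} of Lemma \ref{mult}.
\item[(C)] $w_i=v(x_i)$ for all $i$, and $\fp$ satisfies {\rm(C)} of Lemma \ref{mult}.
\end{itemize}
If $a(w)\ge0$, the initial forms of $\fc$ have order at most $2r$ at $\fp$. Throughout $\Pi_n$ we have $|w|\le6r+6$ and $a(w)\le8$.
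\end{lem}
\begin{proof}
Choose coordinates maximizing $\sum v(x_i)$, which is at most $A(v)$. Order them so that $1=v(x_1)\le v(x_2)\le v(x_3)$. The function $f(s)=a(1,s,s)$ is convex, with $f(0)=1$ and $f(1)\le3$. Its right derivative is $2-\mu(s)/r$, where $\mu(s)$ is the order of the initial forms at $(x_2,x_3)$.

Let $j$ be the least positive integer with $f(j)<0$, or $\mu(j)\le2r$, or $j\ge v(x_2)$. If $j\ge2$, then $f$ has slope at most $-1/r$ on $[1,j-1]$ and $f(j-1)\ge0$. Hence $j\le3r+2$. Put $n=\max\{j-2,0\}$.

If $j<v(x_2)$, take $w=(1,j,j)$. Otherwise take $w_2=v(x_2)$ and $w_3=\min\{v(x_3),1+w_2\}$. An element of $\fp$ violating (B) or (C) could replace one of the coordinates and increase $\sum v(x_i)$. So Lemma \ref{mult} applies, and $a(w)\ge0$ means that the initial forms have degree at most $r|w|$. The last assertion is clear.
\end{proof}

Suppose $a(w)\ge0$, and let $e$ be the denominator of $w$. Complete $ew$ to a basis of $\Z^3$, using $(0,1,0),(0,0,1)$ in case (A) and using $(0,0,1)$ as last vector in case (B). Let $t,\eta,\zeta$ be the dual monomials. Then $v(t)=1/e$, and $v$ has a center in the plane $t=0$ of this $\mathbb A^3$. Let $P$ be a general closed point of the center, and write $\fc\mathcal O_P=t^{ew(\fc)}\fb$.

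The ideal $\fb$ contains a power of $t$, and $\fb|_{t=0}$ has order at most $2r$ at $P$. So, for general linear coordinates $y,z$ at $P$ on the $(\eta,\zeta)$-plane, $\fb$ has order at most $2r$ on the line $t=y=0$. We call $(t,y,z)$ the \emph{chart at $P$}. A valuation $u$ of $\mathcal O_P$ with $u(t)>0$, whose log discrepancy over the chart is $A_P(u)$, has $u(\fm)=eu(t)$ and
\begin{equation}\label{chart}
\begin{aligned}
A(u)&=u(\fm)|w|+A_P(u)-u(t),\\
a(u)&=u(\fm)a(w)+A_P(u)-u(t)-u(\fb)/r.
\end{aligned}
\end{equation}

\section{Tubes}
Let $S=k[[t,y]]$, with fraction field $K$. An ideal $\fb\subseteq S[[z]]$ is \emph{admissible} if it lies in no prime of height one and has order $\mu\le2r$ on $t=y=0$. It is then generated by Weierstrass polynomials $W$ of degree $\mu$. Let $\cF$ consist of the products $W(z-\lambda)^{2r-\mu}$ for two values $\lambda\in k^*$. These polynomials generate $\fb$, are monic of degree $2r$, and have no common factor. Their restrictions to $t=y=0$ have no common nonzero root. By (F1) we may pass freely between the chart at $P$ and $S[z]_{(t,y,z)}$.

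\begin{defn}
Let $\beta$ be a valuation over $S$, let $c\in K$ and $\rho\in\Q$. The \emph{tube} over $\beta$ with \emph{center} $c$ and \emph{radius} $\rho$ is the valuation of $K(z)$ given by
\[T\Big(\sum f_i(z-c)^i\Big)=\min_i\{\beta(f_i)+i\rho\}\]
(cf.\ \cite{Mac}). It is the \emph{Gauss tube} if $c=\rho=0$. The \emph{gain} of $T$ is $\psi(T)=T(\cF)/r-\rho$.
\end{defn}

Centers may also be taken in the completion of $K$. The gain for any other finite set of polynomials is defined in the same way.

For a fixed center, the gain is concave and piecewise linear in $\rho$. Its slopes lie in $[-1,1]\cap\frac1r\Z$, and each breakpoint lies in $\frac1D\beta(K^*)$ for some $D\le2r$. The Gauss tube has gain $0$, and a tube with $T(z)<0$ has negative gain. So a tube of positive gain has $\beta(c)\ge0$, $\rho>0$ and $T(\cF)>0$. Such tubes and the Gauss tube are valuations of $S[z]_{(t,y,z)}$, with $A(T)=A(\beta)+\rho$.

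Since $\cF$ has no common factor, the gains over $\beta$ are bounded above. They therefore have a maximum $\psi(\beta)\ge0$. A tube attaining it is \emph{optimal}. Over a primitive $\beta$ there is an optimal tube of denominator at most $2r$. When the best gain available is $0$, we use the Gauss tube to produce a valuation on $X$.

\begin{lem}\label{suffice}
Let $u$ be an integral valuation of $S[z]_{(t,y,z)}$ with $u(t)>0$, and let $\beta=u|_K$. There is an integral tube $T$ over $\beta$ with $A(\beta)-\psi(T)\le A(u)-u(\cF)/r$.
\end{lem}
\begin{proof}
As $u(z-c)\le A(u)-A(\beta)$, we can choose $c\in K$ maximizing $\rho=u(z-c)$. Let $T$ be the corresponding tube and suppose $u\ne T$. Let $\pi$ be a uniformizer of the valuation ring $\mathcal O_\beta$, and write $\rho/\beta(\pi)=j/n$ in lowest terms.

Extract $T$ from the surface $\operatorname{Spec}\mathcal O_\beta[z]$ by a weighted blow-up. The center of $u$ is a regular point of the extracted curve, given by an irreducible polynomial $\phi$ in $(z-c)^n/\pi^j$. The maximality of $\rho$ gives $n\deg\phi\ge2$. So the strict transform of each $F\in\cF$ has order at most $r$ on the curve at that point. By (F2), $A(u)-A(T)\ge(u(F)-T(F))/r$, and the lemma follows.
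\end{proof}

Let $V=K\oplus Kz$. A basis $\phi_1,\phi_2$ of $V$ \emph{splits} $T$ if $T(f_1\phi_1+f_2\phi_2)=\min_iT(f_i\phi_i)$ for all $f_i\in K$. Every nonzero element of $V$ belongs to such a basis. Let $\delta$ be the determinant of the basis and $\sigma=T(\phi_2/\phi_1)$. Then $\rho=T(\phi_1\phi_2/\delta)$ and $\rho\equiv\pm\sigma$ modulo $\beta(K^*)$. Writing $F=\sum_{|i|\le r}f_i\phi_1^{r-i}\phi_2^{r+i}$, we get
\begin{equation}\label{gain}
r\psi(T)=\min_{F\in\cF,\,i}\{\beta(\delta^rf_i)+i\sigma\}.
\end{equation}
Conversely, every basis and every $\sigma\in\Q$ determine a tube over $\beta$.

A \emph{base chart} is a two-dimensional regular local ring $\mathcal O$ obtained from $S$ by point blow-ups, with regular parameters that we again call $t,y$. Let $\Sigma$ be the cone spanned by two non-proportional monomial valuations $\beta_0,\beta_1$ of it. Let $\mathcal O_\Sigma$ be the local ring at the fixed point of the corresponding toric modification. The next proof follows Herzog's argument for modules on quotient singularities \cite{He}.

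\begin{lem}\label{split}
Tubes $T_0,T_1$ over $\beta_0,\beta_1$ are split by a common basis whose matrix lies in $GL_2(\mathcal O_\Sigma[1/ty])$.
\end{lem}
\begin{proof}
Scale so that the $T_i$ are integral, with centers $c_i$ and radii $\rho_i$. Substitute $t=u_0^{\beta_0(t)}u_1^{\beta_1(t)}$ and $y=u_0^{\beta_0(y)}u_1^{\beta_1(y)}$, and put $R=\mathcal O_\Sigma\otimes_{k[\Sigma^\vee\cap\Z^2]}k[u_0,u_1]$. This is a regular local ring graded by a finite abelian group. Its degree zero part is $\mathcal O_\Sigma$, and $\ord_{u_i}$ extends $\beta_i$.

Consider the elements $f+gz$ with $f,g\in R[1/ty]$ such that $\ord_{u_i}(f+gc_i)\ge0$ and $\ord_{u_i}g\ge-\rho_i$ for $i=0,1$. They form a finitely generated, graded, reflexive $R$-module. It is therefore free with a homogeneous basis. Its localization at $(u_i)$ consists of the linear polynomials on which the extension of $T_i$ is nonnegative. Dividing the basis elements by monomials gives the required basis of $V$.
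\end{proof}

For this basis, expand the $\delta^rf_i$ as Laurent series in $t,y$. Let $\Lambda$ be the set of pairs $(\alpha,i)$ such that the exponent $\alpha\in\Z^2$ occurs in some $\delta^rf_i$. The tube with parameters $\beta\in\Sigma$ and $\sigma$ has gain
\begin{equation}\label{flat}
\frac1r\min_{(\alpha,i)\in\Lambda}\{\langle\beta,\alpha\rangle+i\sigma\}.
\end{equation}
By Dickson's lemma only finitely many terms matter.

In a base chart put $\varphi(s)=\psi(1,s)$. We call $\sup_{s>0}(\varphi(s)-\varphi(0))/s$ the \emph{mass} of the chart.

\begin{lem}\label{concave}
The function $\psi$ is concave on $\Q_{\ge0}^2$, and $\varphi$ is nondecreasing. It is locally piecewise linear for $s>0$, and also at $s=0$ if the mass is finite. Suppose an optimal tube over a primitive $(p,q)$ has denominator $D\le2r$. Then each linear piece of $\psi$ adjacent to $(p,q)$ lies in $\frac1{rD'}\Z^2$ for some multiple $D'\le2r$ of $D$.
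\end{lem}
\begin{proof}
Apply Lemma \ref{split} to two optimal tubes, and let $\psi'$ be the maximum of \eqref{flat} over $\sigma$. Then $\psi'$ is concave, $\psi'\le\psi$ on $\Sigma$, and equality holds at $\beta_0$ and $\beta_1$. So $\psi$ is concave. As $\varphi\ge0$, it is nondecreasing.

By linear programming, each piece of $\psi'$ is either $\alpha/r$ with $(\alpha,0)\in\Lambda$, or
\[(i'\alpha-i\alpha')/(r(i'-i))\quad\text{with }(\alpha,i),(\alpha',i')\in\Lambda,\ i<0<i'.\]
These vectors lie in a fixed discrete set. The initial slope of $\psi'$ at $\beta_0$ lies between the chord slope and the one-sided derivative of $\psi$. Hence it equals that derivative, if finite, once $\beta_1$ is close to $\beta_0$. This gives piecewise linearity.

Now let $T_0$ be the given tube. For an adjacent piece of the first kind take $D'=D$. For one of the second kind, both terms attain the minimum \eqref{flat} at $T_0$. So $(i'-i)\sigma\in\Z$, and we take $D'=i'-i$.
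\end{proof}

In particular, a slope of $\varphi$ exceeding $1$ is at least $1+1/(2r^2)$. Also, if distinct pieces $\ell_1,\ell_2$ as in the lemma meet at $(p,q)$, they have a common denominator at most $4r^3/D$. Thus
\begin{equation}\label{jump}
\ell_1-\ell_2=\lambda\,(q,-p)\quad\text{with }|\lambda|\ge D/(4r^3).
\end{equation}

We next express slopes through residue fields. Let $\beta$ be primitive, with uniformizer $\pi$ and residue field $\kappa$, and let $T$ be a tube over it. The \emph{residual polynomial} of $F=\sum f_i(z-c)^i$ is $\bar F=\sum\bar f_iZ^i\in\kappa[Z]$. Here the sum is over the $i$ attaining $T(F)$, and $\bar f_i$ is the residue of $f_i\pi^{-\beta(f_i)}$. Put $\bar\cF=\{\bar F\mid T(F)=T(\cF)\}$.

We call $\bar\cF$ \emph{semistable} if its members, as binary forms of degree $2r$, have no common factor $\bar\phi^{\,r+1}$ with $\phi\in V$. The possible $\bar\phi$ are all nonzero linear forms if $\rho\in\Z$, and the multiples of $1$ and of $Z$ otherwise. Two tubes over $\beta$ with centers $c,c'$ are both split by one of the bases $(1,z-c)$, $(1,z-c')$, $(z-c,z-c')$. Since \eqref{gain} is concave in $\sigma$, the tube $T$ is optimal if and only if $\bar\cF$ is semistable.

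\begin{defn}
A \emph{direction} of $T$ at a place $Q$ of $\kappa$ is a tube $\nu$ of $\kappa(Z)$ over $\ord_Q$, required to have center $0$ if $\rho\notin\Z$. Its gain for $\bar\cF$ is denoted by $\bar\psi(\nu)$. Its \emph{defect} $\|\nu\|$ is the distance from its radius to $\Z$ if $\rho\in\Z$, and is $0$ otherwise.
\end{defn}

\begin{lem}\label{direction}
Let $T,T_1$ be tubes over monomial valuations $\beta,\beta_1$ of a base chart. Let $\pi,\eta$ be a basis of the group of Laurent monomials with $\beta(\pi)=1$ and $\beta(\eta)=0<\beta_1(\eta)$. Then $T$ has a direction $\nu$ at $\eta=0$ with
\[\bar\psi(\nu)\ge\frac{\psi(T_1)-\beta_1(\pi)\psi(T)}{\beta_1(\eta)}.\]
If $T_1$ is integral and $\beta_1(\eta)=1$, then $\|\nu\|=0$. This holds for any finite set $\cF\subset S[z]$ of nonzero polynomials of degree at most $2r$.
\end{lem}
\begin{proof}
Take a basis $\phi_1,\phi_2$ as in Lemma \ref{split}, and let $\sigma,\sigma_1$ be the parameters of $T,T_1$. Let $\nu$ be the tube split by $\bar\phi_1,\bar\phi_2$ with parameter
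\begin{equation}\label{param}
\bar\sigma=(\sigma_1-\beta_1(\pi)\sigma)/\beta_1(\eta).
\end{equation}
By \eqref{gain}, $r\bar\psi(\nu)$ is the minimum of $\alpha_\eta+i\bar\sigma$ over the $(\alpha,i)\in\Lambda$ with $\langle\beta,\alpha\rangle+i\sigma=r\psi(T)$, where $\alpha_\eta$ is the exponent of $\eta$. For these terms
\[\beta_1(\eta)(\alpha_\eta+i\bar\sigma)=\langle\beta_1,\alpha\rangle+i\sigma_1-r\beta_1(\pi)\psi(T),\]
and $\langle\beta_1,\alpha\rangle+i\sigma_1\ge r\psi(T_1)$. The assertion on the defect follows from \eqref{param}.
\end{proof}

The next lemma is a weighted form of Nagata's bound for sections of ruled surfaces \cite{Na}.

\begin{lem}\label{degree}
Suppose that $\kappa$ is the function field of a curve of genus $g$ and that $\bar\cF$ is semistable. For each place $Q$ let $\nu_Q$ be a direction. Suppose that almost all are Gauss tubes and that $\|\nu_Q\|=0$ outside three places $Q_1,Q_2,Q_3$. Then
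\[\sum_Q\bar\psi(\nu_Q)\le2g+\min_j\|\nu_{Q_j}\|.\]
\end{lem}
\begin{proof}
Let $\nu_Q$ have center $c_Q$ and radius $\rho_Q$. For a residual linear form $\phi$ put $\Delta(\phi)=\sum_Q(\rho_Q-2\nu_Q(\phi))$. Complete $\phi$ to a basis $\phi,\phi'$ of determinant $1$. Some member of $\bar\cF$ equals $f\phi^i\phi'^{\,2r-i}$ modulo $\phi^{i+1}$, with $f\in\kappa^*$ and $i\le r$. For each $Q$ we can add a multiple of $\phi$ to $\phi'$ so that the basis splits $\nu_Q$, and this does not change $f$. So \eqref{gain} gives
\[r\bar\psi(\nu_Q)\le\ord_Qf+(r-i)(\rho_Q-2\nu_Q(\phi)).\]
Hence $\sum\bar\psi(\nu_Q)\le\max\{\Delta(\phi),0\}$. If $\rho\notin\Z$, then $\Delta(1)+\Delta(Z)=0$ and we are done.

Let $\rho\in\Z$, and let $y_Q$ be a uniformizer at $Q$. For integers $a_Q,b_Q$, almost all zero, the lattices $\langle y_Q^{a_Q},y_Q^{b_Q}(Z-c_Q)\rangle$ define a rank two bundle of degree $d=-\sum(a_Q+b_Q)$. A nonzero section $\phi$ has $\nu_Q(\phi)\ge\min\{a_Q,b_Q+\rho_Q\}$, so
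\[\Delta(\phi)\le d+\sum_Q|a_Q-b_Q-\rho_Q|.\]
Every point of $\mathbb R^2$ is within $\ell^1$-distance $1$ of a lattice point whose coordinate sum has prescribed parity. So we can arrange that $d=2g-1$ and that the last sum is at most $1+\min_j\|\nu_{Q_j}\|$. By Riemann--Roch the bundle then has a nonzero section.
\end{proof}

A valuation $\beta$ with $\beta(t)>0$ determines a \emph{chain} of base charts $(t_i,y_i)$, as in \cite{FJ}. Start with $S$ and $t_0=t$. Choose $y_i$ to maximize $\beta(y_i)$, and let $(p_i,q_i)$ be the primitive vector proportional to $(\beta(t_i),\beta(y_i))$. If $\beta$ is monomial in this chart, stop. Otherwise $\beta$ is centered at a point of the divisor $(p_i,q_i)$ where $y_i^{p_i}/t_i^{q_i}$ takes a value in $k^*$, and $p_i\ge2$ by maximality. The next chart is at that point, with $t_{i+1}$ a monomial of order one along the divisor. The chain is finite, and $A(\beta)-\beta(t)=\sum_i\beta(y_i)$. Let $\varphi_i$ and $m_i$ be the function $\varphi$ and the mass of the $i$-th chart.

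\begin{lem}\label{chain}
\begin{itemize}
\item[(1)] Let $m_i^-$ be the left slope of $\varphi_i$ at $q_i/p_i$. Then $m_{i+1}\le m_i^-/p_i+\frac12$. If some optimal tube over $(p_i,q_i)$ is not integral, then $m_{i+1}\le m_i^-/p_i$.
\item[(2)] $m_i\le m_0/(p_0\cdots p_{i-1})+\frac45$.
\end{itemize}
\end{lem}
\begin{proof}
Fix optimal tubes $T_i$ over $\ord_{t_i}$. Write $(p,q)=(p_i,q_i)$ and $\eta=y_i^p/t_i^q$. We use Lemma \ref{direction} to find directions of $T_{i+1}$ at all places of $k(\eta)$.

At $\infty$ use an optimal tube over $(1,s)$, where $0\le s<q/p$. At $0$ use the Gauss tube over $(0,1)$. At the origin of the next chart use an optimal tube over its valuation $(1,s')$. At any other point $\eta=\lambda$, the Gauss tube over $\ord_{\eta-\lambda}$ gives a direction of defect $0$ and nonnegative gain; at almost all points the Gauss direction is one. Since $(p,q)=p(1,s)+(q-ps)(0,1)$, Lemma \ref{degree} yields
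\begin{equation}\label{step}
\frac{\varphi_{i+1}(s')-\varphi_{i+1}(0)}{s'}\le\frac1p\cdot\frac{\varphi_i(q/p)-\varphi_i(s)}{q/p-s}+\epsilon_{i+1}.
\end{equation}
Here $\epsilon_{i+1}\le\frac12$ is the smaller of the defects at $\infty$ and at the next chart. This proves (1).

For (2), take $s=0$ at every step. Take $s'=q_{i+1}/p_{i+1}$, except at the last step, where $s'$ is arbitrary. Use the tubes $T_i$, with a single splitting basis for each pair $T_i,T_{i+1}$. We claim that
\[\epsilon_i/2+\epsilon_{i+1}\le1/2\quad\text{if }p_i=2.\]
We may assume $\epsilon_i,\epsilon_{i+1}>0$. Then the parameters $\sigma,\sigma'$ of $T_i,T_{i+1}$ are integers. Write $t_{i+1}=t_i^ay_i^b$, so that $2a+bq=1$. By \eqref{param}, the direction from $T_{i+1}$ to $T_i$ has parameter $x=(\sigma-a\sigma')/q$. The direction from $T_i$ to $T_{i+1}$ has parameter $(\sigma'-2\sigma)/q\equiv-2x$ modulo $\Z$. The claim follows from $\operatorname{dist}(2x,\Z)\le1-2\operatorname{dist}(x,\Z)$.

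Iterating \eqref{step} accumulates the errors $E_0=0$, $E_{i+1}=E_i/p_i+\epsilon_{i+1}$. We have $E_1\le\frac12$ and $E_{i+1}\le\max\{E_{i-1}/4+\frac12,\ E_{i-1}/6+\frac23\}$. So $E_i\le\frac45$ for all $i$.
\end{proof}

\begin{lem}\label{index}
Suppose that $\fb$ contains a power of $t$, and that all directions at $y=0$ of some optimal tube over $\ord_t$ have gain at most $m$. Let $\beta(t)=1$. Then there is an optimal tube $T$ over some $\beta'$, with $\beta'(t)=1$ and $A(\beta')-\psi(T)\le A(\beta)-\psi(\beta)$, such that either
\begin{itemize}
\item $\beta'=\ord_t$ and $T$ has denominator at most $2r$, or
\item $m>1$ and $T$ has denominator at most $20r^3m$.
\end{itemize}
\end{lem}
\begin{proof}
Lemma \ref{direction} gives $m_0\le m$. If all $m_i\le1$, then $A-\psi$ is nondecreasing along the chain, and we take $\beta'=\ord_t$. By Lemma \ref{chain}(1) this happens whenever $m\le1$.

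Otherwise let $i$ be the last index with $m_i>1$, and put $e_i=p_0\cdots p_{i-1}$. Lemma \ref{chain}(2) gives $e_im_i\le5m$. The function $\varphi_i$ is bounded, because $\fb$ contains a power of $t$. So $s-\varphi_i(s)$ attains its minimum at a breakpoint $s=q/p$. Take $\beta'=(1,s)/e_i$ in the $i$-th chart. By \eqref{jump}, an optimal tube over $(p,q)$ has a denominator $D$ with $pD\le4r^3m_i$. Thus $e_ipD\le20r^3m$.
\end{proof}

To bound $m$ we have to compare charts at different points of a curve. Multiplying $\cF$ by a monomial in $t,y$ only adds a linear function to $\psi$, and Lemma \ref{direction} remains true.

Consider tubes over $\ord_t$. We have $\psi(\ord_t)>0$ exactly when $\fb|_{t=0}$ has order greater than $r$ along a branch through the origin. Such a branch is necessarily of the form $z=c_0(y)$, and we call it \emph{heavy}. At a tube of positive radius with center in $yk[[y]]+tk((y))[[t]]$, the residual sets of all generating sets of $\fb$ span the same $k[[y]]$-module. So any generating set computes the gains of directions at $y=0$. At the Gauss tube the same is true for directions of positive gain, which are valuations of $k[[y,z]]$.

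\begin{lem}\label{rational}
Let $\kappa$ be the function field of a curve. Let $\cG\subset\kappa[t,z]$ be finite and generate an ideal of finite colength in $\kappa[[t,z]]$. Suppose that the order of $\cG|_{t=0}$ at $z=0$ lies in $(r,2r]$. Among the tubes over $\ord_t$ with positive radius and center in $t\kappa[t]$, let $T$ have maximal gain and, subject to this, least radius. Then $\bar\cG$ has degree at most $2r$ and is semistable over $\kappa$ and over every completion of $\kappa$.
\end{lem}
\begin{proof}
The slopes of the gain in the radius are at most $1$, which bounds the degree. Maximality gives semistability over $\kappa$. A common root of multiplicity greater than $r$ is unique, hence purely inseparable over $\kappa$. The completions are separable over $\kappa$, so such a root in a completion would lie in $\kappa$.
\end{proof}

Thus the same $T$ is optimal in every admissible chart in which the curve is the heavy branch.

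\begin{lem}\label{twist}
Let $T$ be a tube over $\ord_t$ with center $c\in tk((y))[[t]]$ and radius $\rho>0$.
\begin{itemize}
\item[(1)] Let $\Phi$ be the substitution $(t,y,z)\mapsto(t+\lambda z^2,y+\lambda'z,z)$, where $\lambda,\lambda'\in k$ and $\lambda=0$ if $\rho\le1$. There is a tube $T'$ of the same kind and radius such that, for all $G$, the value and residual polynomial of $\Phi(G)$ at $T'$ are those of $G$ at $T$.
\item[(2)] Let $\cG\subset k[[t,y,z]]$ be finite. Suppose that $\rho\le1$, or that $\cG$ has order at most $2r$ for the weights $(2,1,1)$. Then $T$ has a direction at $y=0$ of defect $0$ and nonnegative gain for $\cG$.
\end{itemize}
\end{lem}
\begin{proof}
(1) In $k((y))[[t,z]]$ we have $\Phi(z-c)=U(z-c')$, where $c'\in tk((y))[[t]]$ and $U\equiv1$ modulo $(t,z)$. Let $T'$ have center $c'$. As $T'(z)\ge\min\{1,\rho\}$, the map $\Phi$ does not change the $T'$-initial forms of $t$ or of elements of $k((y))$. The assertion follows.

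(2) If $\rho\le1$, we may take $c=0$, and the Gauss direction will do. Otherwise choose $\lambda,\lambda'$ general. Then $\Phi(\cG)$ has order at most $2r$ on $t=y=0$, so its ideal is generated by Weierstrass polynomials of degree at most $2r$. Apply Lemma \ref{direction} to $T'$ and the Gauss tube over $\ord_y$.
\end{proof}

\begin{lem}\label{slope}
Let $B\ge1$. Let $\cG\subset k[t,y,z]$ be finite, and suppose that in each member the coefficient of $t^a$ has degree at most $B(r+a)$. Suppose that for some $l,h\ge0$ the set $y^{-h}\cG$ generates an admissible ideal of $k[[t/y^l,y,z]]$, with $\psi(\ord_t)\le B$. Then, for some optimal tube over $\ord_t$, the gains of all directions at $y=0$ are bounded above effectively in terms of $B$. Here gains are computed for $y^h\cF$ and $\pi=t$.
\end{lem}
\begin{proof}
In this proof, constants depend on $B$.

(a) \emph{There is no heavy branch.} The Gauss tube is optimal. Write $\cG|_{t=0}=y^h\cG_0$, where $h\le Br$. Let $\nu$ be a direction with center $c$, radius $\rho$ and gain $\theta>0$ for $\cG_0$. After decreasing $\rho$, we may assume that the gain has positive left slope at $\rho$. Then some $G\in\cG_0$ has more than $r$ roots $z=\alpha$, counted with multiplicity, with $\ord_y(\alpha-c)\ge\rho$.

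Let $H$ be a general linear combination of the Hasse derivatives of order at most $r$ of the members of $\cG_0$. As there is no heavy branch, $G$ and $H$ share no component through the origin. In the coordinates $y,z-c$ one sees that a differential operator of order $r$ lowers $\nu$ by at most $r(1+\rho)$. So $\ord_yH(y,\alpha)\ge\nu(H)\ge r(\theta-1)$. B\'ezout's theorem gives $r^2(\theta-1)\le(Br)^2$. The gain $\theta+h/r$ is therefore at most $B^2+B+1$.

(b) \emph{There is a heavy branch $z=c_0$.} It lies on a plane curve of degree at most $B$, with function field $\kappa=k(y,c_0)$. Let $Q_0$ be the place of the branch. Apply Lemma \ref{rational} to $\cH=\cG(t,y,c_0+z)$. We get an optimal tube $T$ with center $\sum_{i\ge1}c_it^i$ and radius $\rho$. There is an effective divisor $\Gamma$ of degree $O(1)$ such that
\begin{equation}\label{growth}
\text{all coefficients of }t^az^j\text{ in }\cH\text{ lie in }H^0((r+a)\Gamma).
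\end{equation}

Let $n=\min\{\lceil2B\rceil,\lceil\rho\rceil-1\}$. For $i=1,\dots,n$ in turn, substitute $z\mapsto t(c_i+z)$ in $\cH$ and divide by the largest possible power of $t$. The exponent of this power is at most $2r$. At each step $(Z-c_i)^{r+1}$ divides a nonzero polynomial with coefficients in $H^0(3r\Gamma)$. By Gauss's lemma, the polar divisor $\Gamma_i$ of $c_i$ has degree at most $3\deg\Gamma$. Hence \eqref{growth} persists with $\Gamma$ replaced by $3\Gamma+2\Gamma_i$.

These steps do not change the residual set at $T$, and afterwards $0\le\psi(T)\le B$. Now either $T$ has radius at most $1$, or $n\ge2B$. In the latter case the gain has initial slope at most $B/n\le\frac12$ in the radius. So $\cH$ contains a term $fz^j$ with $f\in\kappa^*$ and $j\le3r/2$.

Let $Q$ be a place with uniformizer $\xi$, and let $d$ be the multiplicity of $\Gamma$ at $Q$. For $i\ge0$, let $h_i$ be the value of $\cH$ for the weights $(d+2i,1,i)$ on $(t,\xi,z)$. Then $h_0\ge-rd$. The set $\xi^{-h_i}\cH$ is regular in the coordinates $(t/\xi^{d+2i},\xi,z/\xi^i)$, and there its $(2,1,1)$-order is $h_{i+1}-h_i$.

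If the radius is at most $1$, put $i=0$. Otherwise let $i$ be least with $h_{i+1}-h_i\le2r$. Then
\[-rd+2ri\le h_i\le\ord_Qf+3ri/2,\]
so $i\le2(d+\ord_Qf/r)$. In both cases the sum of the $i$ over all $Q$ is at most $2\deg\Gamma$.

Apply Lemma \ref{twist}(2) in the new coordinates and undo the rescaling. This gives a direction at $Q$ of defect $0$ and gain at least
\[h_i/r-i-(d+2i)\psi(T)\ge-d-(d+2i)B.\]
The sum of these lower bounds is $-O(1)$, and the genus is $O(1)$. Lemma \ref{degree} now bounds the gain of every direction at $Q_0$.
\end{proof}

\section{Proof of the main theorem}

\begin{prop}\label{ratio}
Every integral valuation $v$ with $v(\fm)=d>0$ is improved by an integral valuation $u$ with $u(\fm)=d$ and $A(u)\le131r^3d$.
\end{prop}
\begin{proof}
Apply Lemma \ref{adapt} to $v/d$. The valuation $dw$ is integral, and it will do if $a(w)<0$. Otherwise put $b=da(w)\in[0,8d]$ and work in the chart at $P$. Let $\beta=v|_K$, and take its chain. Put $L_i=\sum_{j<i}\beta(y_j)$ and $L=\sum_j\beta(y_j)$.

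For $x\in[L_i,L_{i+1}]$, let $\beta_x$ be the valuation $(\beta(t_i),x-L_i)$ of the $i$-th chart. It is integral for $x\in\Z$. By \eqref{chart}, a tube over $\beta_x$ of radius $\rho$ has
\[a=b+x-\psi(T),\qquad A=d|w|+x+\rho.\]
Put $h(x)=x-\psi(\beta_x)$. For $x\in\Z$, let $g(x)$ be the minimum of $x-\psi(T)$ over integral tubes. Rounding the radius shows that $h\le g\le h+\frac12$. By Lemma \ref{suffice}, $b+g(L)\le a(v)$.

Let $x^*$ be the least integer in $[0,L]$ with $g(x^*)\le g(L)$ or $g(x^*)<-b$. Then
\begin{equation}\label{first}
g(x)>g(x^*)\quad\text{and}\quad g(x)\ge-b\qquad\text{for integers }0\le x<x^*.
\end{equation}
We claim that $x^*\le55r^2d$. We may assume that $L_i<x^*\le L_{i+1}$.

First we bound $L_i$. Suppose that $i\ge1$ and $m_{i-1}^-\le1$, and apply Lemma \ref{chain}(1). If the optimal tubes over $\ord_{t_i}$ are integral, then $m_i\le1$ and $g(x^*)\ge h(L_i)=g(L_i)$. If not, then $m_i\le\frac12$ and $g(x^*)\ge h(L_i)+\frac12\ge g(L_i)$. Both contradict \eqref{first}. So $m_{i-1}^->1$ if $i\ge1$. By concavity and Lemma \ref{chain}(1), all earlier slopes exceed $1$ as well. Hence $-b-\frac12\le h(L_i)\le-L_i/(2r^2)$. In all cases we obtain
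\[L_i\le r^2(2b+1),\qquad g(L_i)\le\tfrac12.\]

Next suppose that $x^*-L_i>2r$. Apply Lemma \ref{split} to integral tubes attaining $g(L_i)$ and $g(x^*)$. By \eqref{flat}, $x-\psi(T)$ becomes a convex function $f(x,\sigma)$. It is $1$-Lipschitz in $\sigma$ and takes values in $\frac1r\Z$ at lattice points. The two tubes are lattice points $P_0,P_1$.

By Dirichlet's theorem there is a lattice point $P_2$ with abscissa $x^*-j$, where $1\le j\le2r$, within vertical distance $1/(2r)$ of a point $P_2'$ of the segment $P_0P_1$. By \eqref{first},
\[f(P_2')\ge f(P_1)+1/(2r),\qquad f(P_2')\ge-b-\tfrac12.\]
So $f$ has slope at most $-1/(4r^2)$ along $P_0P_2'$. As $f(P_0)\le\frac12$, we get $x^*-L_i\le4r^2(b+1)+2r$. Therefore $x^*\le r^2(6b+7)\le55r^2d$, as claimed.

Finally, take a tube attaining $g(x^*)$. Keep its center, and choose the least integer radius $\rho\ge0$ for which it improves $v$. If $\rho\ge1$, the gain has slope at least $1/r$ on $[0,\rho-1]$, and $a\ge0$ at radius $\rho-1$. So $\rho\le1+r(b+x^*)$. Thus
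\[A\le(6r+6)d+x^*+1+r(b+x^*)\le131r^3d.\qedhere\]
\end{proof}

\begin{prop}\label{denom}
Every valuation $v$ with $v(\fm)=1$ is improved by a valuation $u$ with $u(\fm)=1$ and denominator $O(r^3)$.
\end{prop}
\begin{proof}
Take $n$ and $w$ from Lemma \ref{adapt}, and let $e$ be the denominator of $w$. Pass to the coordinates $x'=(x_1,x_2/x_1^n,x_3/x_1^n)$, in which $\Pi_n$ becomes $\Pi_0$. Let $\fc'$ be $\fc$ divided by the largest possible power of $x_1$. For $w'\in\Pi_0$ we have
\[a(w')=a_0+w_2'+w_3'-w'(\fc')/r,\qquad a_0\le3.\]
From now on, weights and exponents refer to $x'$.

\smallskip
\emph{Step 1: monomial valuations.} Adding $(x')^{9r}$ to $\fc'$ changes neither the sign of $a$ on $\Pi_0$ nor its nonnegative values. The modified function attains its minimum at a vertex of a domain of linearity, and such a vertex has denominator $O(r^2)$. So we are done unless $a\ge0$ on $\Pi_0$ and $a(v)<a(w)$. Assume both. Then all initial monomials of $\fc'$ on $\Pi_0$ have degree at most $8r$.

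\smallskip
\emph{Step 2: bounded $e$.} Suppose $e\le e_0$, where the absolute constant $e_0$ will be fixed in Steps 3 and 4. Define the chart at $P$ by a basis with nonnegative entries of size $O(1)$. A monomial of $\fc'$ contributing to the coefficient of $t^a$ in $\fb$ has degree $O(r+a)$. If $\psi(\ord_t)>8e$, an optimal tube over $\ord_t$ gives $u$ with $a(u)<0$ and denominator $O(r)$. Otherwise Lemma \ref{slope} applies with $B=O(1)$, and Lemmas \ref{suffice} and \ref{index} give $u$.

\smallskip
\emph{Step 3: large $e$.} A \emph{wall} is a line $\langle w',\alpha\rangle=0$ in the plane $w_1'=1$, where $\alpha\in\Z^3$ has Euclidean length at most $14$. The sides of $\Pi_0$ lie on walls. A point on two walls is \emph{special}. We take $e_0$ so large that $w$ is not special.

Let $w'\in\Pi_0$ be rational and not special. Let $\zeta,\eta$ be the monomials of a reduced basis of $w'^\perp\cap\Z^3$, with $\zeta$ shortest. If $w'$ lies on a wall, then $\zeta$ defines that wall. In case (B) we take $\zeta=x_3/(x_1x_2)$. The lattice lines parallel to $\zeta$ are more than $7\sqrt3>12$ apart, while initial exponents are less than $12r$ apart. Hence
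\begin{equation}\label{width}
\text{the exponents of $\eta$ in the initial forms lie in an interval of length }r.
\end{equation}

Take $w'=w$ and put $z=\zeta-\zeta(P)$. Suppose some initial form is $z^iG$ with $i\le r$ and $z\nmid G$. By \eqref{width}, $G$ has order at most $r$ on $z=0$. By (F2), $A(\nu)\ge\nu(z^iG)/r$ for all valuations $\nu$ of the plane $t=0$ at $P$. So, in the chart at $P$, there is no heavy branch and all directions have gain at most $1$. Lemmas \ref{suffice} and \ref{index} give $a(v)\ge a(w)$, contrary to our assumption.

Thus $z^{r+1}$ divides all initial forms. In particular $\zeta$ defines a wall, which contains $w$. As $P$ is general, the curve $z=0$ contains the center of $v$.

\smallskip
\emph{Step 4: moving along the wall.} Cut the parts of the walls inside $\Pi_0$, once and for all, into segments that span regular cones and have no special interior point. For $e_0$ large, $w$ is interior to one of them. Complete its two primitive end vectors to a basis with nonnegative entries of size $O(1)$, using $(0,0,1)$ in case (B). Rename the dual monomials $t,y,\zeta$. The segment now corresponds to the quadrant of monomial valuations $\beta=(p,q)$ in $t,y$.

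At every interior ray, the initial forms have order at most $2r$ at every point of $z=0$ with $\eta\in k^*$. To see this, apply Lemma \ref{mult} in the original coordinates. In case (C), the binomial defining $z=0$ has no linear term. So, in either case, a linear term forbidden by that lemma would put the ray on a second wall.

Put $\psi_0(\beta)=\beta(\fc')/r$. Its gradients are $O(1)$ by Step 1. Subdivide the quadrant into regular cones on which $\psi_0$ is linear. In the chart of each cone, with third coordinate $z$, the ideal $\fc'$ is a monomial times an admissible ideal. Let $\psi$ be the gain function of the latter, and put $\Psi=\psi_0+\psi$. We claim that $\Psi$ is a well defined piecewise linear function with gradients $O(1)$.

Let $\beta=(p,q)$ be a primitive interior vector, and take $\eta=y^p/t^q$. By \eqref{width}, the only possible heavy branch over $\beta$ is $z=0$. We consider three situations.

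(i) \emph{The curve $z=0$ is heavy.} Lemma \ref{rational} gives a tube $T$ that is optimal on both sides of $\beta$, and $\psi(\beta)>0$. Lemma \ref{twist}(2) gives directions of defect $0$ and nonnegative gain at all $\eta\in k^*$. Lemma \ref{direction} gives directions at $0$ and $\infty$ from optimal tubes on either side. As in \eqref{step}, Lemma \ref{degree} then shows that $\Psi$ is concave across $\beta$. Write the difference of the two adjacent pieces as $\pm\lambda(q,-p)$ with $\lambda\ge0$. The same lemma shows that
\begin{equation}\label{bend}
\text{every direction of $T$ at a point }\eta\in k^*\text{ has gain at most }\lambda+\tfrac12.
\end{equation}

(ii) \emph{The curve $z=0$ is not heavy.} Then $\psi(\beta)=0$. After refining, we may assume that $\beta$ is an edge of our cones. Consider the side $\eta=0$; the other is symmetric. Normalize the initial forms to polynomials in $\eta,z$, not all divisible by $\eta$. Their degree $N$ in $\eta$ is at most $r$, and is $O(r/(p+q))$ by Step 1.

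Take a direction with center $c\ne0$ of order $j>0$. Its gain does not increase beyond the radius $j$, since that would need a factor $(z-c_j\eta^j)^{r+1}$ in a polynomial of $\eta$-degree at most $r$. So it is enough to consider the center $0$. There the gain is at most $N/r$, because some term has degree at most $r$ in $z$. By Lemma \ref{direction}, the mass is $O(1/(p+q))$. Hence the pieces of $\Psi$ adjacent to $\beta$ are $O(1)$.

(iii) \emph{The two ends.} As in Step 2, we may assume that $\psi(1,0)$ and $\psi(0,1)$ are $O(1)$. The chart adjacent to $(1,0)$ has the form $(t/y^l,y,z)$. Apply Lemma \ref{slope} to generators of $\fc'$ divided by their common power of $t$. With Lemma \ref{direction}, it shows that $\partial\Psi/\partial q\le O(1)$ near $(1,0)$. Likewise $\partial\Psi/\partial p\le O(1)$ near $(0,1)$.

On each maximal sector where $\psi>0$, the function $\Psi$ is concave by (i). Its two partial derivatives are therefore monotone there, and (ii) and (iii) bound their extreme values. Elsewhere $\Psi=\psi_0$. This proves the claim, with constants independent of $e_0$.

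At the ray of $w$ we now have $\lambda=O(1/e)$ in \eqref{bend}. Choose $e_0$ so that $\lambda\le\frac12$. By Lemma \ref{twist}(1), a general linear change of projection at $P$ affects neither the gain of $T$ nor its residual set. So Lemma \ref{index} applies in the chart at $P$ with $m=1$. Together with Lemma \ref{suffice}, it gives $a(v)\ge a(w)-\psi(w)$.

Finally, minimize $(a(\beta)-\psi(\beta))/\beta(x_1)$ over the quadrant, where $a(\beta)$ refers to the monomial valuation on the wall. The numerator is a linear function minus $\Psi$. So the minimum is attained at an end or at a breakpoint $(p,q)$ of $\Psi$. Take an optimal tube there of denominator $D\le2r$. At a breakpoint, the claim and \eqref{jump} give $D(p+q)=O(r^3)$, and at an end this is trivial. Since $\beta(x_1)=O(p+q)$, this tube yields the required $u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $v=\val_{E_0}$ compute the mld, and put $d=v(\fm)$. By Proposition \ref{denom}, $v/d$ is improved by some $u$ with $u(\fm)=1$ and denominator $e\le Cr^3$. If $e<d$, then $eu$ improves $v$, and we replace $v$ by $eu$. So we may assume $v(\fm)\le Cr^3$.

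By Proposition \ref{ratio}, $v$ is improved by an integral valuation $j\val_E$ with $j\val_E(\fm)=v(\fm)$ and $k_E+1\le131r^3\val_E(\fm)$. The number $j\,a(E;X,\fa)$ is negative or at most the mld. Hence $E$ computes the mld.
\end{proof}

\section{Proofs of examples}
For a divisor $E$ with center $0$, put $w_i=\val_E(x_i)\ge1$ and $A=k_E+1$. Then $A\ge w_1+w_2+w_3$.

\begin{proof}[Proof of Example \ref{e1}]
We have
\[\frac1a+\frac1b+\frac1{c-1}=\frac1r,\qquad\frac1a+\frac1b+\frac1c=\frac1r\Big(1-\frac1{abc}\Big).\]
So the threshold is as stated and the mld is $-\infty$, while adding $\fm^{c-1}$ makes the pair log canonical.

If $E$ computes the mld, then each of $cw_1,bw_2,aw_3$ is at least $rA+1$. Hence $rA\ge(rA+1)(1-1/(abc))$, that is, $rA+1\ge abc$. It follows that $\val_E(\fm)=\min w_i\ge ab>r^3$. Moreover
\[w_1\le A-w_2-w_3<A-rA\Big(\frac1a+\frac1b\Big)=\frac A{ab},\]
so $A>r^3\val_E(\fm)$.
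\end{proof}

\begin{proof}[Proof of Example \ref{e2}]
Put $m=\min\{nw_1,3w_2,2w_3\}$. Then $A\ge w_1+w_2+w_3\ge\lambda m$, with equality for the monomial valuation $(6,2n,3n)$. So the mld is $0$. A divisor computing it has $m=nw_1\ge n$, and hence $A\ge n\lambda$.
\end{proof}

\end{document}
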